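\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SR}{\mathcal{R}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Id}{Id}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
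\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\title{Existence of distributions with prescribed nilpotentisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which manifolds carry a distribution whose nilpotentisation is, at every point, a given Carnot algebra. When the algebra has moduli this is a system of nonlinear differential equations, not an open condition. We solve it on every parallelizable manifold, in every homotopy class of framings and in families, for Carnot algebras of any step with $k$ generators and at most $k-3$ generic relations. This answers, in that range, the existence part of a question of \'A.~del Pino. It also realises non-maximal growth vectors on all parallelizable manifolds. The case without relations is the known existence theorem for maximal growth distributions of rank greater than $2$.

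The proof degenerates the equations to a system that is solved by convex integration. We then invert the linearised equations by differential operators with a pole of finite order in the degeneration parameter, and conclude by a Nash--Moser iteration.
\end{abstract}
\maketitle

\section{Introduction}

The first invariant of a regular bracket-generating distribution $\SD\subset TM$ is its \emph{nilpotentisation} $\SL(\SD)$, which assigns a Carnot (that is, stratified) Lie algebra to each point of $M$. Much of the theory assumes that all these algebras are isomorphic to a single algebra $\fg$. We then say that $\SD$ is \emph{of type} $\fg$. This is the setting of N.~Tanaka's prolongation \cite{Ta} and of the metric geometry of manifolds with constant tangent \cite{LOW,LY}. The present article asks which closed manifolds carry such a distribution.

The known $h$-principles for bracket-generating distributions concern \emph{open} conditions. They cover contact structures \cite{BEM}, even-contact structures \cite{McD}, Engel structures \cite{Vo,CPPP}, hyperbolic $(4,6)$-distributions \cite{MAP} and generic corank-$2$ distributions of odd rank \cite{JZ}. In each case the algebra $\fg$ is stable under perturbation. Such algebras are rare \cite{AM}. For arbitrary dimension and step, J.~Mart\'inez-Aguinaga \cite{MA} proved the full $h$-principle for distributions of maximal growth and rank $k>2$. This fixes the dimensions of the layers of $\SL(\SD)$, but the isomorphism class of the algebra is free to change from point to point.

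The following two questions, which we paraphrase, are answered in \cite{MA} for that open condition.

\begin{question}[\'A.~del Pino \cite{Pino}]\label{Q1}
Consider the distributions whose nilpotentisation is a fixed generic graded Lie algebra $\fg$, or lies in a generic family. Can one decide from $\fg$ whether they are classified by an $h$-principle?
\end{question}

\begin{question}[M.~Kazarian and B.~Shapiro \cite{KS}]\label{Q2}
Which manifolds carry distributions whose Lie flags have constant ranks, and in particular the largest possible ones?
\end{question}

If $\fg$ is fixed and has moduli, or if the ranks are not maximal, one has to solve differential \emph{equations} on a closed manifold. We do so for the following class of algebras. Let $\ff$ be the free real Lie algebra on $k$ generators of degree $1$, and let
\[
\fh=\ff/(R_1,\dots,R_c)=\fh_1\oplus\fh_2\oplus\cdots,
\]
where $R_a$ is homogeneous of degree $d_a\geq 2$.

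\begin{definition}\label{admissible}
The relations are \textbf{non-characteristic} if there is a basis $x_0,\dots,x_{k-1}$ of $\ff_1$ with the following property. Write
\[
R_a=\sum_{b=1}^{k-1}\lambda_{ab}\ad_{x_0}^{d_a-1}x_b+(\text{terms of degree}\geq2\text{ in }x_1,\dots,x_{k-1}).
\]
Then the matrix $(\lambda_{ab})$ has rank $c$. We call $\fh$ \textbf{admissible} if, in addition, $c\leq k-3$.
\end{definition}

For any degrees $d_1,\dots,d_c$ with $c\leq k-3$, this holds on a non-empty Zariski open set of relations. Our main result is the following.

\begin{theorem}\label{main}
Let $\fh$ be admissible, let $r\geq 2$, and let $\fg=\fh/\fh_{>r}$. Every parallelizable manifold $M$ of dimension $\dim\fg$ carries a smooth distribution $\SD$ together with an isomorphism of bundles of graded Lie algebras $\SL(\SD)\cong M\times\fg$.

If $M$ is closed, every framing of $M$ is homotopic to one induced by such an isomorphism. The same holds for families of framings parametrised by a closed manifold.
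\end{theorem}

For instance, Theorem \ref{main} applies to the generic step-$2$ algebra of rank $k$ whose second layer has dimension $\binom k2-c$, for $c\leq k-3$. For $c=k-3$ these algebras depend on about $k^3/2$ moduli. By J.~Mitchell's theorem \cite{Mi}, $M$ also carries a sub-Riemannian metric all of whose tangent cones are isometric to a prescribed sub-Riemannian Carnot group with Lie algebra $\fg$.

Suppose that the only graded automorphisms of $\fg$ are those acting on $\fg_1$ by a scalar. Then a distribution of type $\fg$ reduces the structure group of $TM$ to $\R^*$, and we get a complete criterion.

\begin{corollary}
Let $\fg$ be as in Theorem \ref{main}, with no other graded automorphisms. A simply connected manifold of dimension $\dim\fg$ carries a distribution of type $\fg$ if and only if it is parallelizable.
\end{corollary}

Our second theorem has no restriction on the dimension and addresses Question \ref{Q2}. Given $k$ and $d_1,\dots,d_c$, define integers $0=n_0<n_1=k<n_2<\cdots$ by
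\begin{equation}\label{series}
\prod_{j\geq1}(1-u^j)^{n_j-n_{j-1}}=1-ku+u^{d_1}+\cdots+u^{d_c}.
\end{equation}

\begin{theorem}\label{growth}
Let $\fh$ be admissible and let $n_{r-1}<n\leq n_r$ with $r\geq 2$. Every parallelizable $n$-manifold carries a smooth distribution with growth vector $(n_1,\dots,n_{r-1},n)$ whose nilpotentisation is a quotient of $\fh$ at every point.
\end{theorem}

For $c=0$ this is the existence theorem of \cite{MA}. For the single relation $[x_0,x_1]+[x_2,x_3]$ in rank $4$ the growth vector begins with $(4,9,25,\dots)$, whereas the maximal one begins with $(4,10,30,\dots)$.

\begin{remark}
Some hypothesis on $\fg$ is necessary. A distribution modelled on the octonionic Heisenberg algebra is locally flat \cite{Ya}, so the only closed simply connected manifold carrying one is $S^{15}$.

A count suggests that the bound $c\leq k-3$ is close to the limit of any method based on underdetermined equations. In step $2$ and corank $q=\binom k2-c$, a distribution depends on $kq-(k+q)$ functions modulo diffeomorphisms. Fixing its type imposes at least $cq-(k^2-1)$ equations. For $k\geq9$ there are more equations than unknowns already at $c=k+2$.

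We prove existence only. We do not show that two formally homotopic distributions of type $\fg$ are homotopic, so the classification part of Question \ref{Q1} remains open for these algebras.
\end{remark}

The proof runs as follows. Rescaling the generators degenerates the relations to the monomials $\ad_{x_0}^{d_a-1}x_a$ (Section \ref{sec:prelim}). Relations need only hold modulo $\SD$. In the limit we can therefore satisfy them by \emph{defining} the generator $X_{a+1}$ to be $\ad_{X_0}^{d_a-1}X_a$. What remains is an open condition on $k-c\geq3$ vector fields, which we solve by convex integration (Section \ref{sec:model}). The use of frames and of higher order convex integration follows \cite{MA}. Here, however, brackets of equal length have different differential orders, and we need a Hall basis adapted to the order.

Returning to the original relations is a singular perturbation that loses derivatives. In Section \ref{sec:inverse} we invert the linearised equations near a generic limit solution, with polynomial control in the parameter. The idea that generic underdetermined operators have differential right inverses is M.~Gromov's \cite[2.3.8]{Gro}; see also R.~De Leo \cite{DL}. That theorem does not apply directly, since our operator has a fixed special form, is considered only along solutions, and degenerates with the parameter. Section \ref{sec:exact} contains the Nash--Moser iteration.

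\section{Distributions with prescribed relations}\label{sec:prelim}

\subsection{The nilpotentisation}
Let $\Gamma^j$ be the module of vector fields spanned by the brackets of at most $j$ sections of $\SD$. The distribution is \emph{regular} if each $\Gamma^j$ is the module of sections of a subbundle $\SD_j$. The ranks of the $\SD_j$ form the \emph{growth vector}. The Lie bracket makes
\[
\SL(\SD)=\SD_1\oplus\SD_2/\SD_1\oplus\cdots
\]
a bundle of graded Lie algebras. If $\SD_r=TM$, a splitting of the flag identifies $\SL(\SD)$ with $TM$. An isomorphism $\SL(\SD)\cong M\times\fg$ thus induces a framing of $M$, well defined up to homotopy once a basis of $\fg$ is fixed.

For $f\in\ff$ and a tuple of vector fields $X=(X_0,\dots,X_{k-1})$, we write $f(X)$ for the vector field obtained by substituting $X_i$ for $x_i$.

\subsection{Degenerating the relations}
Fix an admissible $\fh$. Put
\[
s_a=d_a-1\geq1,\qquad m=k-1-c\geq2 .
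\]
After a linear change of $x_1,\dots,x_{k-1}$ we may assume that $\lambda_{ab}=\delta_{ab}$. Then
\begin{equation}\label{rescale}
R_a^\eps:=\eps^{-1}R_a(x_0,\eps x_1,\dots,\eps x_{k-1})=\ad_{x_0}^{s_a}x_a+\eps P_a,
\end{equation}
where $P_a$ is a Lie polynomial of degree $s_a+1$ with coefficients in $\R[\eps]$. Let $\fh^\eps=\ff/(R_1^\eps,\dots,R_c^\eps)$. For $\eps\neq0$ the rescaling identifies $\fh^\eps$ with $\fh$.

By Lazard elimination \cite[Ch.~0]{Reu}, $\ff$ is the semidirect product of $\R x_0$ with the free Lie algebra on the elements $\ad_{x_0}^jx_i$, for $i\geq1$ and $j\geq0$. Hence $\fh^0$ is the semidirect product of $\R x_0$ with the free Lie algebra on
\begin{equation}\label{letters}
\ad_{x_0}^jx_a\quad(1\leq a\leq c,\ 0\leq j<s_a),\qquad \ad_{x_0}^jx_{c+i}\quad(1\leq i\leq m,\ j\geq0).
\end{equation}
The Hilbert series of its enveloping algebra is the inverse of
\[
(1-u)\Big(1-\sum_a(u+\cdots+u^{s_a})-\frac{mu}{1-u}\Big)=1-ku+\sum_au^{d_a}.
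\]
So $\dim\fh^0_{\leq j}=n_j$, by \eqref{series} and the Poincar\'e--Birkhoff--Witt (PBW) theorem.

Choose $b_1,b_2,\ldots\in\ff$, ordered by degree, which project to a basis of $\fh^0$. We take $b_1=x_0$, and we take the other $b_i$ to be bracket monomials in the elements \eqref{letters}. In each degree $j\geq2$ we begin with $\ad_{x_0}^{j-1}x_{c+1}$ and $\ad_{x_0}^{j-1}x_{c+2}$, in this order.

For fixed $j$ and small $\eps$, the $b_i$ of degree $j$ span $\fh_j^\eps$, because spanning is an open condition. The rescaling multiplies each $b_i$ by a power of $\eps$. Therefore \emph{the $b_i$ of degree $j$ span $\fh_j$}.

\subsection{Reduction to a statement about vector fields}

\begin{theorem}\label{fields}
Let $M$ be a closed manifold of dimension $n>k$ with a framing $\Phi$. There are smooth vector fields $X_0,\dots,X_{k-1}$ such that:
\begin{itemize}
\item[i)] each $R_a(X)$ is a linear combination of the $X_i$ with smooth coefficients;
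\item[ii)] $b_1(X),\dots,b_n(X)$ is a framing homotopic to $\Phi$.
\end{itemize}
The same holds for families of framings parametrised by a closed manifold.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{growth}, assuming Theorem \ref{fields}]
Let $M$ be closed, let $n_{r-1}<n\leq n_r$, and let $\SD$ be spanned by the $X_i$. By i), if $f$ is an element of degree $j$ of the ideal $(R_1,\dots,R_c)$, then $f(X)\in\Gamma^{j-1}$. By induction, $\Gamma^j$ is spanned by $b_1(X),\dots,b_{n_j}(X)$. By ii), $\SD$ is regular with growth vector $(n_1,\dots,n_{r-1},n)$.

The assignment $x_i\mapsto X_i$ induces a surjective homomorphism $M\times\fh\to\SL(\SD)$. Since $\dim\fh_j\leq n_j-n_{j-1}$, it is bijective in each degree $j$ with $n_j\leq n$. Taking $M$ to be a torus shows that $\dim\fh_{\leq j}=n_j$ for all $j$. Thus Theorem \ref{main} is the case $n=n_r$.

An open parallelizable $n$-manifold immerses in the $n$-torus by Hirsch's theorem, and we pull back a distribution from the torus.
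\end{proof}

The equality $\dim\fh_{\leq j}=n_j$ is not new: non-characteristic relations are strongly free in the sense of D.~Anick \cite{An}.

The rest of the article proves Theorem \ref{fields}. Let $T$ be the first vector field of $\Phi$. We keep $X_0=T$ fixed throughout. For suitable functions $\mu_1,\dots,\mu_c$ and small $\eps>0$ we will solve
\begin{equation}\label{system}
E_a(X):=\ad_T^{s_a}X_a-X_{a+1}+\eps\big(P_a(X)-\mu_aX_{k-1}\big)=0,\qquad a=1,\dots,c,
\end{equation}
subject to ii). By \eqref{rescale}, the fields $T,\eps X_1,\dots,\eps X_{k-1}$ then satisfy i) and ii). The functions $\mu_a$ serve only to make the linearisation invertible.

\section{Convex integration and the limit system}\label{sec:model}

\begin{proposition}\label{limit}
For $\eps=0$, the system \eqref{system} has a solution $X^0$ satisfying condition ii) of Theorem \ref{fields}.
\end{proposition}

\subsection{Ampleness}
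A subset of an affine space is \emph{ample} if the convex hull of each of its path components is the whole space. Preimages of ample sets under affine surjections are ample. We use two classical examples \cite{Gro,MA}. The injective $w'\times w$ matrices form an ample set if $w'>w$, since the complement has codimension at least $2$. They also form an ample set if $w'=w\neq1$.

Let $W\to M$ be a vector bundle. A \emph{principal subspace} of $J^j(W)$ is obtained from a jet at a point $p$ by adding all elements $\tau^j\otimes\xi$, where $\tau\in T_p^*M$ is fixed and $\xi\in W_p$. We need the following form of Gromov's theorem.

\begin{theorem}[{\cite[2.4.3]{Gro}, \cite{Spr}}]\label{CI}
Let $\SR\subset J^j(W)$ be open and meet every principal subspace in an ample set. Every section of $\SR$ whose projection to $J^{j-1}(W)$ is holonomic is homotopic, through sections of $\SR$, to a holonomic section.
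\end{theorem}

\subsection{Hall bases and the order of a bracket}
Let $\fl$ be the free Lie algebra on $t,z_1,\dots,z_m$. Let $U$ be its enveloping algebra, and let $U_j\subset U$ be the span of the products of at most $j$ elements of $\fl$. Define a linear map $\delta:\fl\to U^m$ by
\[
\delta t=0,\qquad \delta z_i=\text{the $i$-th basis vector},\qquad \delta[u,v]=u\,\delta v-v\,\delta u .
\]
For vector fields $Z=(Z_1,\dots,Z_m)$, the linearisation of $Z\mapsto u(T,Z)$ is $\delta u$, with elements of $\fl$ acting by Lie derivatives. Put
\[
\fl^{(j)}=\{u\in\fl:\delta u\in U_j^m\}.
\]
For $u\in\fl^{(j)}$, let $\sigma_j(u)\in(\Sym^j\fl)^m$ be the class of $\delta u$ modulo $U_{j-1}^m$. For $j\geq1$ the kernel of $\sigma_j$ is $\fl^{(j-1)}$.

\begin{lemma}\label{quasilinear}
For $j\geq1$ we have $\sigma_j(\fl^{(j)})\subset(\Sym^j\fl^{(j-1)})^m$. Moreover $\ker\delta=\R t$.
\end{lemma}

\begin{proof}
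Give generators depth $0$. Give a bracket monomial $[u,v]$ depth one more than the larger of the depths of $u$ and $v$. Order the monomials totally, so that deeper monomials are larger and $t$ is the smallest.

The Hall elements are the generators and the monomials $[u,v]$ such that $u>v$ are Hall elements and, if $u=[u',u'']$, also $u''\leq v$. They form a basis of $\fl$. This holds for any total order with $[u,v]>v$; see \cite[Thm.~4.9]{Reu}, where the opposite order is used. Each Hall element other than $t$ has the form
\[
h=[\cdots[[z_i,v_1],v_2],\dots,v_p],\qquad v_1\leq\cdots\leq v_p,
\]
and its depth is $p$.

Order the commutative monomials in Hall elements by the exponent of the largest variable in which they differ. We claim that $h\in\fl^{(p)}$, that $\sigma_p(h)$ involves only Hall elements of depth less than $p$, and that its lowest term is $(-1)^pv_1\cdots v_p\,\delta z_i$. This is clear for $p=0$. For $p\geq1$ write $h=[u,v_p]$. Then $u$ and $v_p$ have depth at most $p-1$, and by induction
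\[
\sigma_p(h)=u\,\sigma_{p-1}(v_p)-v_p\,\sigma_{p-1}(u).
\]
Every monomial of the first summand contains $u$, which is larger than $v_1,\dots,v_p$. The claim follows.

The lowest term determines $h$, so the symbols of the Hall elements $h\neq t$ of depth $p$ are linearly independent. Hence $\ker\delta=\R t$, and $\fl^{(j)}$ is spanned by the Hall elements of depth at most $j$. This proves the lemma.
\end{proof}

Write $\ev(u)\in T_pM$ for the value of $u(T,Z)$ at $p$. If $u\in\fl^{(j)}$, the linearisation of $u(T,Z)$ has order at most $j$, so $\ev(u)$ depends only on the $j$-jet of $Z$. By Lemma \ref{quasilinear}, the principal symbol $\ev(\sigma_j(u))$ depends only on the $(j-1)$-jet. Thus \emph{$\ev(u)$ is affine in the derivatives of order $j$}, with linear part given by this symbol.

\subsection{Eliminating the equations}
Let $n_{r-1}<n\leq n_r$. Put $e_1=1$, $e_{a+1}=e_a+s_a$ and $e=e_{c+1}$. Put $e'=e$ if $n\geq n_{r-1}+2$, and $e'=e+1$ if $n=n_{r-1}+1$. Define a homomorphism $\psi:\ff\to\fl$ by $\psi(x_0)=t$ and
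\[
\psi(x_a)=\ad_t^{e_a}z_1\quad(1\leq a\leq c+1),\qquad \psi(x_{c+i})=\ad_t^{e'}z_i\quad(2\leq i\leq m).
\]
Then $\psi(\ad_{x_0}^{s_a}x_a)=\psi(x_{a+1})$ for $1\leq a\leq c$. So for \emph{every} $Z$, the fields $X_i=\psi(x_i)(T,Z)$ solve \eqref{system} with $\eps=0$. The exponent $e'$ is chosen so that two unknowns occur with top order, which will give ampleness.

Let $B\subset\fl$ be the span of $\psi(b_1),\dots,\psi(b_n)$. Put $B_j=B\cap\fl^{(j)}$ and $J=e+r-1$.

\begin{lemma}\label{B}
The following statements hold.
\begin{itemize}
\item[i)] $\dim B=n$, and $B$ contains $\ad_t^Jz_1$ and $\ad_t^Jz_2$.
\item[ii)] $B_0=\R t$ and $B_J=B$.
\item[iii)] $\sigma_j(B_j)\subset(t\cdot\Sym^{j-1}B_{j-1})^m$ for $j\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $\psi$ sends the elements \eqref{letters} to distinct elements $\ad_t^jz_i$. By Lazard elimination, the $\psi(b_i)$ are linearly independent. An element of degree $j$ of the ideal $(R_1^0,\dots,R_c^0)$ has the same image under $\psi$ as an element of $\ff_{<j}$. By induction, $\psi(\ff_{\leq j})$ is spanned by $\psi(b_1),\dots,\psi(b_{n_j})$. In particular $\psi(\ff_{\leq r-1})\subset B$.

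Now $\ad_t^Jz_1=\psi(\ad_{x_0}^{r-1}x_{c+1})$. Also $\ad_t^Jz_2$ equals $\psi(\ad_{x_0}^{r-1}x_{c+2})$ if $e'=e$, and $\psi(\ad_{x_0}^{r-2}x_{c+2})$ if $e'=e+1$. This proves i).

Extend $\psi(b_1),\dots,\psi(b_n)$ to a basis of $\fl$, ordered so that $t$ comes last, and use the corresponding PBW basis of $U$. Let $b$ be one of $b_1,\dots,b_n$, of degree $d\leq r$. By the chain rule, each component of $\delta\psi(b)$ is a combination of terms $u\,t^f$. Here $u$ is a product of $d-1$ elements $\psi(x_i)$, and $f\geq1$ is the exponent $e_a$ or $e'$ of a generator occurring in $b$.

Reordering $u$ creates only brackets lying in $\psi(\ff_{\leq d-1})\subset B$, and does not increase the total degree. Hence $u\,t^f$ is a combination of PBW monomials in the basis of $B$ that end in $t$ and have length at most $d-1+f$. This length is at most $J$. Indeed $f\leq e+1$, and $f\leq e$ when $d=r$. Together with Lemma \ref{quasilinear}, this gives ii) and iii).
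\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
Regard $\Phi$ as a bundle isomorphism $M\times B\to TM$ with $\Phi(t)=T$. Let $\SR_j\subset J^j(TM^{\oplus m})$ be the open set of jets for which $\ev$ is injective on $B_j$.

\emph{Each $\SR_j$, $1\leq j\leq J$, is ample.} Take a jet in $\SR_j$ and a covector $\tau$. Along the corresponding principal subspace, $\ev|_{B_j}$ changes by $\sum_i\ell_i\otimes\xi_i$ with arbitrary $\xi_i\in T_pM$. Here $\ell_i(u)$ is the value at $\tau$ of the $i$-th component of $\ev(\sigma_j(u))$. Let $N\subset B_j$ be the common kernel of the $\ell_i$, and let $w$ be its codimension. Then $\ev|_N$ is fixed and injective, while $\ev$ is arbitrary on a complement of $N$. Dividing $T_pM$ by $\ev(N)$, we see that the slice of $\SR_j$ is the preimage, under an affine surjection, of the injective matrices of size $(n-\dim B_j+w)\times w$.

If $j<J$, then $\dim B_j<n$ by Lemma \ref{B} i), and the slice is ample. Let $j=J$. If $\tau(T)=0$, then $w=0$ by Lemma \ref{B} iii). If $\tau(T)\neq0$, then $w\geq2$, because $\ell_i(\ad_t^Jz_{i'})=\tau(T)^J\delta_{ii'}$ for $i,i'\in\{1,2\}$. In both cases the slice is ample.

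\emph{Induction on the order.} Suppose that $Z$ is given and that $\ev|_{B_{j-1}}$ extends to a framing $\Phi'$ homotopic to $\Phi$. For $j=1$ any $Z$ will do. The composite
\[
B_j/B_{j-1}\xrightarrow{\ \sigma_j\ }(\Sym^jB_{j-1})^m\xrightarrow{\ \ev\ }(\Sym^jT_pM)^m
\]
is injective. By duality, the $j$-jets lying over the $(j-1)$-jet of $Z$ map affinely \emph{onto} the linear extensions of $\ev|_{B_{j-1}}$ to $B_j$. Those with $\ev|_{B_j}=\Phi'|_{B_j}$ therefore form an affine bundle over $M$, contained in $\SR_j$. Apply Theorem \ref{CI} to a section of this bundle. We obtain a new $Z$ for which $\ev|_{B_j}$ is homotopic to $\Phi'|_{B_j}$ through monomorphisms. This homotopy extends to a homotopy of framings, which completes the step. The case $j=J$ is the proposition.
\end{proof}

If $c=0$ there is nothing left to solve, so from now on $c\geq1$.

\section{Inverting the linearised system}\label{sec:inverse}

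\subsection{Jet-coordinates on the space of solutions}
We work in a chart in which $T=\partial_1$. Let $\SP$ be the polynomial ring over $\R[\eps]$ in the components of all the derivatives $\partial^\alpha X_i$ ($i\geq1$) and $\partial^\alpha\mu_a$. Denote the total derivatives by $D_1,\dots,D_n$. Let $I\subset\SP$ be the ideal generated by the components of all the $D^\beta E_a$. We often use the following observation:
\begin{equation}\label{count}
\text{each monomial of $P_a(X)$ contains exactly $s_a$ derivatives in total.}
\end{equation}

Call the components of $\partial^\alpha X_a$ with $a\leq c$ and $\alpha_1\geq s_a$ \emph{principal} variables. Write $y$ for the collection of all other jet variables. By \eqref{count}, the equations $D^\beta E_a=0$ with $|\beta|=N-s_a$ are affine in the variables of order $N$. Their matrix with respect to the principal variables of order $N$ is square and congruent to the identity modulo $\eps$. Solving by induction on $N$, we find that
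\[
A:=(1+\eps\SP)^{-1}(\SP/I)
\]
is the localisation of $\R[\eps,y]$ at $1+\eps\R[\eps,y]$. The $D_i$ act on $A$.

For $\eps=0$ the equations express $X_2,\dots,X_{c+1}$ as derivatives of $X_1$. Thus $A/\eps A=\R[y]$ is the ring of differential polynomials in the \emph{free data}
\[
\omega=(X_1,X_{c+2},\dots,X_{k-1},\mu_1,\dots,\mu_c),
\]
and the variables $y$ are exactly the jet variables of $\omega$.

Let $L$ be the linearisation of $E=(E_1,\dots,E_c)$ with respect to $X_1,\dots,X_{k-1}$. It is a matrix of differential operators with $cn$ rows. For a row $p$ belonging to $E_a$, put $o(p)=s_a$. Keep only the columns belonging to $X_1,\dots,X_c$, and take the symbol of order $o(p)$ in row $p$. This gives a square matrix $\Sigma(\zeta)$. Its determinant is homogeneous in $\zeta$, and
\begin{equation}\label{det}
\det\Sigma(\zeta)\equiv\zeta_1^{\,n(s_1+\cdots+s_c)}\pmod\eps .
\end{equation}

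Let $\Delta$ be the ring of differential operators in $D_1,\dots,D_n$ with coefficients in $A[\eps^{-1}]$. Consider the right $\Delta$-module $\SC=\Delta^{cn}/L\Delta^{(k-1)n}$, with its standard generators $\gamma_p$, and the ideal
\[
\fa=\{h\in A:\ \gamma_ph=0\text{ for all }p\}.
\]
Thus $h\in\fa$ if and only if $L\circ G=\eps^Nh\Id$ for some $N$ and some matrix $G$ of differential operators over $A$. Note that $\eps h\in\fa$ implies $h\in\fa$. Let $\fa_0$ be the image of $\fa$ in $\R[y]$. Our goal is to show that the zero set of $\fa_0$ has infinite codimension.

\subsection{Invertibility at the generic solution}
The next proof adapts Gromov's count of parameters. It is here that we use the functions $\mu_a$.

\begin{lemma}\label{generic}
The ideal $\fa$ is not zero.
\end{lemma}

\begin{proof}
Let $K=\R(\eps,y)$ be the field of fractions of $A$. If $\fa=0$, then $\SC\otimes_AK\neq0$. Passing to formal adjoints, we get a non-zero left module over $K[D_1,\dots,D_n]$ generated by the components of a solution of $L^*\varphi=0$. Let $K'$ be the field of fractions of its symmetric algebra over $K$. This is a differential field extending $K$, and it contains a non-zero solution $\varphi=(\varphi_1,\dots,\varphi_c)$, with $\varphi_b\in(K')^n$.

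Extend the $\eps$-adic valuation of $K$ to $K'$. We do not need it to be compatible with the derivations. Let $s$ be the largest $s_b$ with $\varphi_b\neq0$. Among the components of the $\varphi_b$ with $s_b=s$, choose one of least valuation. Say it is $\phi\neq0$, the $p$-th component of $\varphi_a$.

Write $P_{bi}^*$ for the adjoint of the linearisation of $P_b$ with respect to $X_i$. We use the equations $E_b=0$ and the following parts of $L^*\varphi=0$:
\begin{align}
(-D_1)^{s_b}\varphi_b-\varphi_{b-1}+\eps\sum_{b'}P_{b'b}^*\varphi_{b'}&=0\qquad(b\leq c,\ s_b\leq s),\label{adj1}\\
\Big(\sum_b P_{b,k-1}^*\varphi_b-\sum_b\mu_b\varphi_b\Big)_p&=0.\label{adj2}
\end{align}
Here $\varphi_0=0$. Equation \eqref{adj2} comes from the unknown $X_{k-1}$, after division by $\eps$. It has this form because $k-1\geq c+2$.

Call $X_{c+1},\dots,X_{k-1}$ and the $\mu_b$ with $b\neq a$ the \emph{parameters}. Assign weights to the remaining variables as follows:
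\[
\partial^\alpha X_b\ (b\leq c):\ |\alpha|,\qquad D^\alpha\varphi_b\ (s_b\leq s):\ |\alpha|+s-s_b,\qquad \partial^\alpha\mu_a:\ |\alpha|+s.
\]
Let $N>\max_bs_b$. Differentiate $E_b=0$ in all ways $N-s_b$ times, and \eqref{adj1} and \eqref{adj2} in all ways $N-s$ times. By \eqref{count}, the resulting equations involve only variables of weight at most $N$ and derivatives of parameters of order at most $N$. They are affine in the variables of weight $N$. We regard them as a square linear system for the components of
\begin{equation}\label{unknowns}
\partial^\beta\partial_1^{s_b}X_b\quad(|\beta|=N-s_b),\qquad \phi^{-1}D^\beta D_1^{s_b}\varphi_b,\quad \partial^\beta\mu_a\quad(|\beta|=N-s).
\end{equation}

Divide the derivatives of \eqref{adj1} and \eqref{adj2} by $\phi$. In these equations, a derivative of $X$ of order $N$ can only multiply an undifferentiated $\varphi_b$ with $s_b=s$. So all entries of the matrix are polynomials in $\eps$, the undifferentiated $X_i$, and the components of $\phi^{-1}\varphi_b$ with $s_b=s$. They lie in the valuation ring. Modulo its maximal ideal, which contains $\eps$, the matrix is triangular with diagonal entries $\pm1$. Hence it is invertible.

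Let $K_N\subset K'$ be generated over $\R(\eps)$ by the variables of weight at most $N$ and the derivatives of parameters of order at most $N$. Put $\nu=mn+c$, so that the parameters have $\nu-1$ components. By induction on $N$, the unknowns \eqref{unknowns} can be omitted from the generators. Apart from finitely many, the remaining weighted variables have $\alpha_1<s_b$. Therefore
\[
\operatorname{trdeg}_{\R(\eps)}K_N\leq(\nu-1)\binom{N+n}{n}+O(N^{n-1}).
\]
But $K_N$ contains the derivatives of order at most $N-s$ of the parameters and of $\mu_a$. These are $\nu\binom{N-s+n}{n}$ of the independent variables $y$. For large $N$ this is a contradiction.
\end{proof}

\subsection{The locus of non-invertibility}
The following lemma is a form of the familiar fact that the support of a module of differential equations is characteristic. We write $Dh=(D_1h,\dots,D_nh)$.

\begin{lemma}\label{characteristic}
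Let $\fp\subset A$ be a prime minimal over $\fa$. Then $\det\Sigma(Dh)\in\fp$ for every $h\in\fp$.
\end{lemma}

\begin{proof}
Suppose that $\Sigma(Dh)$ is invertible over $A_\fp$, and work in the localisation $\SC_\fp$. Consider the statement
\[
(*_N)\qquad \gamma_p\,h^{\max(N-o(p),0)}=0\quad\text{for all }p.
\]
It holds for large $N$, by minimality of $\fp$. Assume $(*_{N+1})$ with $N\geq0$. If $o(p)>N$, then $\gamma_p=0$. If $o(p)\leq N$, then for each column $q$ occurring in $\Sigma$ the Leibniz rule gives
\[
L_{pq}\circ h^N=\frac{N!}{(N-o(p))!}\,h^{N-o(p)}\,\Sigma_{pq}(Dh)+h^{N-o(p)+1}L'_{pq}
\]
for some operator $L'_{pq}$. Multiplying the relation $\sum_p\gamma_pL_{pq}=0$ on the right by $h^N$, we obtain
\[
\sum_{o(p)\leq N}\frac{N!}{(N-o(p))!}\,\gamma_p\,h^{N-o(p)}\,\Sigma_{pq}(Dh)=0\qquad\text{for all }q.
\]
Since $\Sigma(Dh)$ is invertible, $(*_N)$ follows. Finally $(*_0)$ says that all $\gamma_p$ vanish in $\SC_\fp$. This contradicts $\fa\subset\fp$.
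\end{proof}

We now let $\eps$ tend to $0$. Geometrically, tangent spaces of the zero set of $\fa$ converge to those of its limit. By \eqref{det} the limit must then be invariant under $D_1$, which is impossible in finite positive codimension.

\begin{lemma}\label{height}
No prime of finite height in $\R[y]$ contains $\fa_0$.
\end{lemma}

\begin{proof}
Suppose that $\fq$ is such a prime. We may take it minimal over $\fa_0$. The primes generated by its intersections with an exhausting sequence of polynomial subrings in finitely many variables form a chain inside $\fq$. This chain stabilises, so $\fq$ is finitely generated. Split the variables as $y=(y',y'')$, where $y'$ is finite and $y''$ is a transcendence basis of $\R[y]/\fq$. Put $\Lambda=\R(y'')$.

Let $\fQ\subset A$ be the preimage of $\fq$. Then $A_\fQ$ is the localisation of $\Lambda[\eps,y']$ at a maximal ideal. Choose a prime $\fp\subset\fQ$ minimal over $\fa$. Since $\eps$ is not a zero divisor modulo $\fa$, we have $\eps\notin\fp$. Since $\fQ$ is minimal over $\fp+(\eps)$, Krull's principal ideal theorem gives $\dim A_\fQ/\fp A_\fQ=1$. So $\fp$ defines an algebraic curve over $\Lambda$ through the point $\fQ$, and $\eps$ is not constant on it. A Puiseux expansion of a branch gives a local homomorphism of $\Lambda[\eps]$-algebras
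\[
\pi:A_\fQ\longrightarrow\overline\Lambda[[\eps^{1/q}]]
\]
with kernel $\fp A_\fQ$. If $\fq=0$, then $y'$ is empty and $\fp=0$, contrary to Lemma \ref{generic}. So $\fq\neq0$.

\emph{There is $f\in\fq$ with $D_1f\notin\fq$.} List the variables $y$ by non-decreasing order of differentiation. Let $y_*$ be the first one such that $\fq$ is generated by polynomials in the variables up to $y_*$. Some such generator $f$ has $\partial f/\partial y_*\notin\fq$. Otherwise $\fq$ would be stable under $\partial/\partial y_*$, and so would be generated by the coefficients of these generators as polynomials in $y_*$. The variable $D_1y_*$ occurs in no generator, and its coefficient in $D_1f$ is $\partial f/\partial y_*$. Hence $D_1f\notin\fq$.

View $f$ as an element of $A$. Then $\rho=\pi(f)$ has no constant term, and $\pi(D_1f)$ is a unit. The series $\rho$ is algebraic over $\Lambda(\eps)$. Let $H\in\R[y'',\eps][Y]$ be its minimal polynomial, with denominators cleared. Then $h=H(f)$ lies in $\fp$, and $H_Y(\rho)\neq0$.

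For $v\in y''$, the derivation $\partial/\partial v$ extends to $\overline\Lambda$, and acts on series coefficient by coefficient. Differentiating $H(\rho)=0$ gives $H_v(\rho)=-H_Y(\rho)\,\partial\rho/\partial v$. Therefore
\[
\pi(D_ih)=H_Y(\rho)\,\zeta_i,\qquad \zeta_i=\pi(D_if)-\sum_v\frac{\partial\rho}{\partial v}\,\pi(D_iv),
\]
where $v$ runs over the variables of $y''$ occurring in $H$. The series $\partial\rho/\partial v$ have no constant term. So all $\zeta_i$ lie in $\overline\Lambda[[\eps^{1/q}]]$, and $\zeta_1$ is a unit. By \eqref{det} and homogeneity, $\pi(\det\Sigma(Dh))\neq0$. This contradicts Lemma \ref{characteristic}.
\end{proof}

\begin{proposition}\label{inverse}
For every integer $d$ there are an integer $N$, finitely many $h_i\in\SP$, and matrices $G_i$, $Q_i$ of differential operators over $\SP$ such that:
\begin{itemize}
\item[i)] $L\circ G_i=\eps^Nh_i\Id+Q_i$, and the coefficients of $Q_i$ lie in $I$;
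\item[ii)] the images of the $h_i$ in $\R[y]$ define an algebraic set of codimension greater than $d$ in a space of finite jets of $\omega$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\fa_0$ as the union of an increasing sequence of finitely generated ideals. Each has finitely many minimal primes, and each of these contains a minimal prime of the preceding ideal. Suppose that every ideal in the sequence had a minimal prime of height at most $d$. By K\"onig's lemma we could choose such primes in an increasing chain. The chain would stabilise at a prime containing $\fa_0$, contrary to Lemma \ref{height}. Hence finitely many $h_i\in\fa$ satisfy ii).

Over $A$ we have identities $L\circ G_i=\eps^Nh_i\Id$. Compose them on the right with multiplication by a high power of a suitable element of $1+\eps\SP$. This clears all denominators, gives identities over $\SP/I$, and does not change the images of the $h_i$ in $\R[y]$. Lifting to $\SP$ gives i).
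\end{proof}

\section{Existence of exact solutions}\label{sec:exact}

\subsection{An approximate right inverse}
Cover $M$ by finitely many charts in which $T=\partial_1$, and take a subordinate partition of unity $\{\chi\}$. Apply Proposition \ref{inverse} with $d=n$.

Let $X^0$ be given by Proposition \ref{limit}, and let $\mu$ be arbitrary. The pair is determined by its free data $\omega$. Condition ii) of Theorem \ref{fields} survives $C^\infty$-small changes of $\omega$. By Thom's transversality theorem, we may therefore assume that in each chart the jet of $\omega$ misses the algebraic set of Proposition \ref{inverse} over the support of $\chi$. We fix these $X^0$ and $\mu$.

The function $\sum_jh_j^2$, evaluated on the jets of $(X,\mu)$, is positive on the support of $\chi$ when $\eps=0$ and $X=X^0$. It remains positive for nearby $\eps$ and $X$. For a $c$-tuple $f$ of vector fields, put
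\[
\Psi(X)f=\eps^{-N}\sum_\chi\sum_iG_i\Big(\frac{h_i\,\chi f}{\sum_jh_j^2}\Big).
\]
The coefficients of the $Q_i$ are linear combinations of derivatives of $E(X)$. Hence
\begin{equation}\label{approx}
L(X)\Psi(X)f=f+Q(X)\big(E(X),f\big),
\end{equation}
where $Q(X)$ is a bilinear differential operator.

Denote the $C^j$-norm by $\|\cdot\|_j$. We can choose an integer $\ell\geq1$ and a number $\eta>0$ with the following property. The operator $E$ has order at most $\ell$. For $0<\eps\leq\eta$ and $\|X-X^0\|_\ell\leq\eta$, the operators $\eps^\ell\Psi(X)$ and $\eps^\ell Q(X)$ have order at most $\ell$. Their coefficients are functions of $\eps$ and of the $\ell$-jet of $X$ that are smooth up to and including $\eps=0$.

\subsection{An approximate solution}
Put $X^{(0)}=X^0$. Define $X^{(i+1)}$ by keeping the free data unchanged and setting, successively for $a=1,\dots,c$,
\[
X^{(i+1)}_{a+1}=\ad_T^{s_a}X^{(i+1)}_a+\eps\big(P_a(X^{(i)})-\mu_aX^0_{k-1}\big).
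\]
These are polynomials in $\eps$ with smooth coefficients. By induction, $X^{(i+1)}-X^{(i)}$ and $E(X^{(i)})$ are divisible by $\eps^{i+1}$. Thus $Y_0:=X^{(12\ell)}$ tends to $X^0$ in $C^\infty$ as $\eps\to0$, and $\|E(Y_0)\|_0\leq\eps^{12\ell}$ for small $\eps$.

\subsection{The iteration}
It is known that an inverse with a quadratic error, as in \eqref{approx}, suffices for the Nash--Moser method \cite{Ze,Ham}. We need to control the dependence on $\eps$, so we give the argument, following the scheme of \cite{SR}.

\begin{proposition}\label{NM}
For all small $\eps>0$ the system \eqref{system} has a smooth solution $X^\eps$, and $X^\eps\to X^0$ in $C^\infty$ as $\eps\to0$.
\end{proposition}

\begin{proof}
Take smoothing operators $S_\theta$, $\theta\geq1$, on the closed manifold $M$, with
\[
\|S_\theta\xi\|_{j+q}\leq C_{j,q}\,\theta^q\|\xi\|_j,\qquad \|\xi-S_\theta\xi\|_j\leq C_{j,q}\,\theta^{-q}\|\xi\|_{j+q}.
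\]
Let $\eps\leq1/2$, $\theta_0=\eps^{-\ell}$ and $\theta_{i+1}=\theta_i^{5/4}$. Define
\[
f_i=E(Y_i),\qquad \xi_i=-\Psi(Y_i)f_i,\qquad Y_{i+1}=Y_i+S_{\theta_i}\xi_i .
\]
All constants below are independent of $i$ and $\eps$. We prove by induction that, for small $\eps$,
\begin{equation}\label{induction}
\|Y_i-X^0\|_{2\ell}\leq\eta,\qquad \|f_i\|_0\leq\theta_i^{-12}.
\end{equation}
This holds for $i=0$. Assume it up to the index $i$.

Both $f_i$ and $\eps^\ell\xi_i$ are smooth functions of $\eps$ and of the $2\ell$-jet of $Y_i$, which stays in a compact set. The usual composition estimate and $\eps^{-\ell}\leq\theta_i$ give
\[
\|f_i\|_j+\|\xi_i\|_j\leq C_j\,\theta_i\,(1+\|Y_i\|_{j+2\ell}),
\]
and therefore
\[
1+\|Y_{i+1}\|_{j+2\ell}\leq C_j\,\theta_i^{2\ell+1}(1+\|Y_i\|_{j+2\ell}).
\]
The same holds at the earlier indices. Put $\kappa=8\ell+8$. At the $i$-th step the quantity $\theta_i^{-\kappa}(1+\|Y_i\|_{j+2\ell})$ is multiplied by at most $C_j/\theta_i$, so it is bounded by a constant depending only on $j$. Thus
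\[
\|f_i\|_j+\|\xi_i\|_j\leq C_j\,\theta_i^{\kappa+1}\qquad\text{for every }j.
\]

The exponent does not depend on $j$. Interpolating between \eqref{induction} and a sufficiently high norm gives $\|f_i\|_j\leq C_j\theta_i^{-11}$ for every $j$. Then $\|\xi_i\|_0\leq C\theta_i\|f_i\|_\ell\leq C\theta_i^{-10}$, and a second interpolation gives
\begin{equation}\label{small}
\|\xi_i\|_j\leq C_j\,\theta_i^{-9}\qquad\text{for every }j.
\end{equation}
Summing over the steps, $\|Y_{i+1}-Y_0\|_j\leq C_j\theta_0^{-9}$. For small $\eps$ this proves the first inequality of \eqref{induction} at the index $i+1$.

By Taylor's formula and \eqref{approx},
\[
f_{i+1}=-Q(Y_i)(f_i,f_i)+L(Y_i)(S_{\theta_i}\xi_i-\xi_i)+O\big(\|S_{\theta_i}\xi_i\|_\ell^2\big)
\]
in the $C^0$-norm. Hence
\[
\|f_{i+1}\|_0\leq C\big(\theta_i\|f_i\|_\ell^2+\theta_i^{-9}\|\xi_i\|_{\ell+9}+\|\xi_i\|_\ell^2\big)\leq C\theta_i^{-18}.
\]
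For small $\eps$ this is at most $\theta_i^{-15}=\theta_{i+1}^{-12}$, which completes the induction.

By \eqref{small}, the $Y_i$ converge in $C^\infty$ to some $X^\eps$. It satisfies $E(X^\eps)=0$ and $\|X^\eps-Y_0\|_j\leq C_j\eps^{9\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
For small $\eps>0$, the fields $b_1(X^\eps),\dots,b_n(X^\eps)$ are close to $b_1(X^0),\dots,b_n(X^0)$, so they form a framing homotopic to $\Phi$. Put $X=(T,\eps X_1^\eps,\dots,\eps X_{k-1}^\eps)$. This multiplies each vector of the framing by a positive constant, so ii) holds. By \eqref{rescale} and \eqref{system},
\[
R_a(X)=X_{a+1}+\eps\mu_aX_{k-1},
\]
which is i).

For a family parametrised by a closed manifold $\Pi$, we work on $M\times\Pi$ with vector fields tangent to $M$. All our operators differentiate only along $M$. In Section \ref{sec:model} the covector $\tau$ is replaced by its restriction to $TM$, and the proof of ampleness is unchanged. Section \ref{sec:inverse} is purely algebraic. In the present section we use charts preserving the projection to $\Pi$, take $d=n+\dim\Pi$, and take norms and smoothing operators on $M\times\Pi$.
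\end{proof}

\end{document}
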